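\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\av}[1]{\langle #1\rangle_N}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Cov}{\operatorname{Cov}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Schr\"odinger Lattices with Phase Noise]
{Nonlinear Schr\"odinger Lattices with Phase Noise: Derivation of the Heat Equation}
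\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60K35; Secondary 60H07, 82C70, 37K60}
\keywords{Fourier's Law, Green--Kubo Formula, Hydrodynamic Limit, Non-Gradient Systems, Wiener Chaos}

\begin{abstract}
The discrete nonlinear Schr\"odinger equation is studied when the phase at each site is perturbed by an independent white noise. This noise moves no mass, so all transport comes from the Hamiltonian dynamics. For saturable nonlinearities, the mass density is shown to converge under diffusive scaling to the solution of a nonlinear heat equation, from every smooth positive initial profile. For a larger class, which contains the focusing and defocusing cubic equations, the equilibrium fluctuations are shown to obey the linearized equation. Both results hold in every dimension and at every fixed strength of the noise and of the nonlinearity. The diffusion coefficient is given by the Green--Kubo formula; it is positive, and it is constant only for the linear equation.
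\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Consider the discrete nonlinear Schr\"odinger equation with phase noise,
\begin{equation}\label{nls}
d\psi_x=i\Big(\sum_{y\sim x}\psi_y+v(|\psi_x|^2)\psi_x\Big)dt
+i\sqrt{2\gamma}\,\psi_x\circ dw_x,\qquad x\in(\Z/N\Z)^d,
\end{equation}
where $v$ is a real function, $\gamma>0$, and the $w_x$ are independent standard Wiener processes. The total mass $\sum_x|\psi_x|^2$ is conserved. At times of order $N^2$, its density is expected to follow a heat equation
\begin{equation}\label{heat}
\partial_t\bar\rho=\nabla\cdot\big(D(\bar\rho)\nabla\bar\rho\big).
\end{equation}
This is a case of the problem of deriving Fourier's law from a Hamiltonian lattice \cite{BLR}; see \cite{ILP} for a numerical study of the Schr\"odinger lattice. Even with noise, the established derivations rely on at least one of the following simplifications:
\begin{enumerate}
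\item[(i)] The Hamiltonian dynamics is linear.
\item[(ii)] The noise itself carries the conserved quantity from site to site.
\item[(iii)] The coupling between the sites tends to zero.
\end{enumerate}

None of these is available for \eqref{nls} with non-constant $v$. We prove two results for this equation, for all $d\ge1$ and $\gamma>0$.
\begin{itemize}
\item Let $v$ be saturable, for example $v(n)=\lambda n/(1+n)$, and start from independent Gaussian variables with a smooth positive variance profile. Then at time $N^2t$ the system is in local equilibrium, with the profile given by \eqref{heat} (Theorem \ref{th:hydro}). The profile need not be close to a constant.
\item Let $v(n)-\lambda n$ be bounded for some real $\lambda$, as it is for the cubic equation. Then the equilibrium fluctuations of the mass converge to the Ornstein--Uhlenbeck process associated with \eqref{heat} (Theorem \ref{th:fluct}).
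\end{itemize}
The function $D$ is positive and is not constant (Theorem \ref{th:D}). For the cubic equation we obtain only the second result; the obstacle to the first is described in Remark \ref{rm:cubic}.

For constant $v$, equation \eqref{nls} is the model of Haken and Strobl \cite{HS}, and its second moments satisfy a closed system. Kang and Schenker \cite{KS} proved diffusion for linear equations with Markov potentials. Letizia \cite{Le} obtained the heat equation for the linear chain with phase noise; this is the closest earlier result. Hannani and Olla \cite{HO} studied thermalization of the nonlinear equation under a different mass-conserving noise. We know of no earlier proof of either of the two results above for a non-constant $v$.

Among oscillator chains, the harmonic case is treated in \cite{Si} and \cite{CLO}. For anharmonic chains with on-site noise, Bernardin and Olla \cite{BO} proved convergence of the Green--Kubo formula, and Liverani and Olla \cite{LO} found the weak coupling limit. Olla and Sasada \cite{OS} obtained the equilibrium fluctuations with a noise of type (ii).

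As in Varadhan's non-gradient method \cite{Va} and the work of Landim and Yau \cite{LY}, the main task is to write the current as a gradient, a time derivative, and a small remainder. The usual tools are a spectral gap for the noise at fixed total mass and a sector condition. Both fail here, because every function of the masses is annihilated by the noise. We use instead the Wiener chaos of the invariant measure. In each chaos, the hopping term followed by averaging over the phases is the boundary operator of a graph, and the correctors come from the finite cycles of that graph. The different orders are joined by a truncation argument taken from the graded and relaxed sector conditions \cite{SVY,HTV}.

Away from equilibrium we follow Yau's relative entropy method \cite{Yau,FUY}. It is applied after passing to the limit, as in weak-strong uniqueness for measure-valued solutions \cite{BDS}. An exact product rule for the correctors replaces the two-block estimate and the replacement lemmas of the non-gradient theory.

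Sections \ref{sec:gen} and \ref{sec:chaos} describe the generator and its action on the chaos. Section \ref{sec:cor} constructs $D$, and Section \ref{sec:fl} treats the fluctuations. The hydrodynamic limit occupies Sections \ref{sec:le}--\ref{sec:hydro}.

We write $\T=(\mathbb R/\Z)^d$ and $\psi_x=\sqrt{n_x}\,e^{i\theta_x}$. As lattice vectors, $e$ and $e'$ range over the standard basis of $\Z^d$. The shifts act on functions by $\tau_y\psi_x=\psi_{x+y}$, and $\nabla_e=\tau_e-1$, while $\partial_e$ is a derivative on $\T$. Under the measure $\mu_\rho$, with expectation $\E_\rho$, the $\psi_x$ are independent circular Gaussian variables with $\E_\rho n_x=\rho$; $\mu_0$ is the unit mass at zero. Constants $C$ and $c$ do not depend on $N$.

\section{The Generator and the Current}\label{sec:gen}

The function $v$ is smooth on $[0,\infty)$ and satisfies one of two assumptions:
\begin{enumerate}
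\item[\textbf{A1}] For some real $\lambda$, the function $v(n)-\lambda n$ is bounded.
\item[\textbf{A2}] For some real $v_\infty$, $\sqrt n\,(v(n)-v_\infty)\to0$ as $n\to\infty$, and $n^kv^{(k)}(n)$ is bounded for every $k\ge1$.
\end{enumerate}
Clearly \textbf{A2} implies \textbf{A1}, which is assumed from now on.

\begin{example}
The cubic nonlinearity $v(n)=\lambda n$ satisfies \textbf{A1}. The nonlinearity $v(n)=\lambda n/(1+n)$ of photorefractive waveguide arrays \cite{HMSK} satisfies \textbf{A2}. So does every smooth $v$ that equals $\lambda n$ up to a prescribed level and is eventually constant.
\end{example}

The solution of \eqref{nls} stays on a sphere and therefore exists for all time. With $\Theta_x=\partial/\partial\theta_x$, the generator is
\[
L=K+V+\gamma S,\qquad K=\sum_{\{x,y\}:\,x\sim y}X_{xy},\quad
V=\sum_xv(n_x)\Theta_x,\quad S=\sum_x\Theta_x^2,
\]
where $X_{xy}$ is the real vector field of the system $\dot\psi_x=i\psi_y$, $\dot\psi_y=i\psi_x$. In $L_2(\mu_\rho)$ the operators $K$ and $V$ are antisymmetric and $S$ is symmetric, so $\mu_\rho$ is invariant. If $\cC f(\psi)=f(\bar\psi)$, then $\cC K\cC=-K$ and $L^*=\cC L\cC$.

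By a \emph{local function} we mean a smooth function of finitely many $\psi_x$, $x\in\Z^d$, that grows at most polynomially together with all its derivatives in the phases. For large $N$ it is also a function on the discrete torus. Let $\Pi$ be the average over all phases, and put $f^\circ=f-\Pi f$. Call $f$ \emph{radial} if $f=\Pi f$, and \emph{oscillating} if $\Pi f=0$. Then
\[
\Pi V=V\Pi=\Pi S=S\Pi=\Pi K\Pi=0,\qquad \Pi L=\Pi K.
\]

Put $z_{xy}=\bar\psi_x\psi_y$, $j_{xy}=2\im z_{xy}$, and $j_e=j_{0e}$. Direct computation gives
\begin{equation}\label{cons}
Ln_x=Kn_x=-\sum_{y\sim x}j_{xy}
\end{equation}
and, for $y\ne0$,
\begin{equation}\label{Lz}
\begin{gathered}
Kz_{0y}=i\sum_{|a|=1}(1-\tau_{-a})z_{0,y+a},\\
Vz_{0y}=i\big(v(n_y)-v(n_0)\big)z_{0y},\qquad Sz_{0y}=-2z_{0y}.
\end{gathered}
\end{equation}
In particular,
\begin{equation}\label{jdec}
2\gamma j_e=-2\nabla_en_0+Vj_e-Lj_e
+2\sum_{|a|=1,\ a\ne-e}(1-\tau_{-a})\re z_{0,e+a}.
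\end{equation}
For constant $v$ the term $Vj_e$ vanishes, and \eqref{jdec} is Fick's law with $D=1/\gamma$.

\begin{lemma}\label{lm:div}
If $x\sim y$ and $c$ is a smooth function of finitely many masses, then
\[
\Pi K(c\,j_{xy})=\Big(\frac{\partial}{\partial n_y}-\frac{\partial}{\partial n_x}\Big)(2c\,n_xn_y).
\]
\end{lemma}
\begin{proof}
We have $\Pi Kj_{xy}=2(n_x-n_y)$ and $\Pi j_{xy}^2=2n_xn_y$. The product of the currents through two different bonds is oscillating. Now use \eqref{cons} and the product rule.
\end{proof}

\begin{definition}
A polynomial $F$ in $\psi,\bar\psi$ is \emph{admissible} if there are radial polynomials $g_e$ such that
\begin{equation}\label{adm}
\Pi KF=\sum_e\nabla_eg_e.
\end{equation}
\end{definition}
Radial polynomials and the currents $j_e$ are admissible, and $\cC$ preserves admissibility.

\section{The Wiener Chaos Space Modulo Shifts}\label{sec:chaos}

Fix $\rho>0$. For real local functions define
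\[
(f,g)=\sum_x\Cov_\rho(f,\tau_xg)
=\lim_{\Lambda\uparrow\Z^d}\frac1{|\Lambda|}
\Cov_\rho\Big(\sum_{x\in\Lambda}\tau_xf,\sum_{x\in\Lambda}\tau_xg\Big),
\]
where $\Lambda$ runs over cubes. Let $\cH$ be the resulting Hilbert space, with norm $\|\cdot\|$. Constants and gradients are zero in $\cH$. By the second formula, identities and inequalities in $L_2(\mu_\rho)$ pass to $\cH$ when the operators involved commute with the shifts. If $f$ depends on $l$ sites, then $\|f\|^2\le l^2\E_\rho f^2$.

The Wick monomials ${:}\psi^\alpha\bar\psi^{\alpha'}{:}$ form an orthogonal basis of the complexification of $L_2(\mu_\rho)$ \cite{J}. The shifts permute the non-constant ones freely, so their classes modulo shifts form an orthogonal basis of the complexification of $\cH$. Thus $\cH=\bigoplus_{k\ge1}\cH_k$, where $k=|\alpha|+|\alpha'|$ is the order of the chaos. Expansion in this basis shows that a polynomial $F$ is admissible if and only if $\Pi KF=0$ in $\cH$.

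The flows of $X_{xy}$ and $\Theta_x$ are unitary linear maps, and hence commute with Wick ordering. Consequently, $K$ and $S$ act on Wick monomials as they do on ordinary monomials, and they are bounded operators on each $\cH_k$. The operator $-S$ is diagonal, with eigenvalues $\sum_x(\alpha_x-\alpha'_x)^2$.

Let $\cH_\pm$ be the completions of the oscillating polynomials in the norms
\[
\|f\|_\pm^2=\big(f,(-S)^{\pm1}f\big).
\]
The two spaces are dual to each other, and $\|f\|_-\le\|f\|\le\|f\|_+$. For an oscillating local function $\phi$, integration by parts gives
\begin{equation}\label{Dphi}
\|\phi\|_-^2=\E_\rho(\cD\phi)^2,\qquad
\cD\phi=\sum_x\tau_{-x}\Theta_x(-S)^{-1}\phi.
\end{equation}

Write $V=\lambda V_0+V_1$, where $V_0=\sum_xn_x\Theta_x$ and $V_1$ corresponds to the bounded function $v_1(n)=v(n)-\lambda n$.

\begin{lemma}\label{lm:V}
For $f\in\cH_+$ we have $\|V_1f\|_-\le\sup|v_1|\,\|f\|_+$. If also $f\in\cH_k$, then $V_0f$ has components only of orders $k-2$, $k$, and $k+2$, and $\|V_0f\|_-\le C\rho k\|f\|_+$.
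\end{lemma}
\begin{proof}
Let $\Pi_x$ be the average over $\theta_x$. For polynomials $f$ and $g$,
\[
\E_\rho[g\,Vf]=\sum_x\E_\rho\big[(g-\Pi_xg)\,v(n_x)\,\Theta_xf\big],
\]
and $\E_\rho(g-\Pi_xg)^2\le\E_\rho(\Theta_xg)^2$. This gives the first bound. Multiplication by $\psi_x$ or $\bar\psi_x$ is $\sqrt\rho$ times the sum of a creation and an annihilation operator. Hence multiplication by $n_x$ changes the order by $0$ or $\pm2$, and its norm on the $k$th chaos is at most $4\rho(k+2)$. This gives the rest.
\end{proof}

\begin{lemma}\label{lm:cycles}
\begin{enumerate}
\item The oscillating admissible polynomials from the $k$th chaos are dense in $\{f\in\cH_k:\Pi f=0,\ \Pi Kf=0\}$.
\item If $k\ge3$, then $\Pi K\cH_k$ is dense in $\Pi\cH_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
All operators are real, so we may use complex coefficients. For odd $k$ we have $\Pi\cH_k=0$, and there is nothing to prove. Let $k=2l$. The radial monomials are
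\[
[\alpha]=\frac{{:}\psi^\alpha\bar\psi^\alpha{:}}{\alpha!},\qquad|\alpha|=l.
\]
The operator $K$ moves one factor of a monomial to a neighboring site. Hence $\Pi K$ annihilates all basis monomials except the multiples of
\[
[\eta;x,y]=\frac{{:}\psi^{\eta+\delta_x}\bar\psi^{\eta+\delta_y}{:}}
{i\,\eta!\,(\eta_x+1)(\eta_y+1)},\qquad|\eta|=l-1,\quad x\sim y,
\]
and for these
\[
\Pi K[\eta;x,y]=[\eta+\delta_y]-[\eta+\delta_x].
\]
Thus $\Pi K$ is the boundary operator of a directed graph, whose vertices and edges are the classes of $[\alpha]$ and of $[\eta;x,y]$ modulo shifts. For fixed $k$ and $\rho$, the norms of these vectors lie between two positive constants, so we may use the counting $\ell_2$ norms. We must show that the finitely supported cycles are dense in the $\ell_2$ cycles and, if $l\ge2$, that the boundary operator has dense range. For $l=1$ the graph is finite.

Let $l\ge2$, and label the $l$ particles. This gives the Cayley graph of the group $(\Z^d)^l/\Z^d\simeq\Z^{d(l-1)}$, with one generator $s$ for each of the $2dl$ moves of a single particle. Our graph is its quotient by the permutations of the labels. Summation over orbits is bounded on $\ell_2$, commutes with the boundary, and preserves finiteness of support. It maps the permutation-invariant chains isomorphically onto the chains of the quotient. It is therefore enough to consider the Cayley graph.

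After the Fourier transform, the boundary operator is multiplication by the row vector $b(\omega)=(e^{i\omega\cdot s}-1)_s$. This vector is non-zero almost everywhere, so the range is dense. The Hermitian matrix $B=|b|^2I-b^*b$ has trigonometric polynomials as entries, and $bB=0$. Hence $B$ maps finitely supported chains to finitely supported cycles. If an $\ell_2$ cycle $z$ is orthogonal to all of these, then $0=B\hat z=|b|^2\hat z$, and $z=0$.
\end{proof}

The last paragraph proves the familiar absence of non-constant harmonic functions of finite energy on a lattice; compare \cite{BLPS}.

\section{The Corrector and the Diffusion Coefficient}\label{sec:cor}

We keep $\rho>0$ fixed. For admissible $F$ we have $LF=(LF)^\circ$ in $\cH$, so $LF$ is an element of $\cH_-$.

\begin{theorem}\label{th:dense}
The elements $LF$, with $F$ admissible, are dense in $\cH_-$.
\end{theorem}
\begin{proof}
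Suppose that $u\in\cH_+$ annihilates them all. Let $u_k$ be its component in $\cH_k$, and put $u^k=u_1+\dots+u_k$. If $F$ is radial, then $LF=KF$; it follows that $\Pi Ku_k=0$ for every $k$. By Lemma \ref{lm:V}, the map $F\mapsto(LF)^\circ$ is bounded from $\cH_k$ to $\cH_-$. Lemma \ref{lm:cycles} therefore gives $(u,Lu^k)=0$.

The operators $K$ and $S$ preserve the order of the chaos, and $K$ and $V$ are antisymmetric. Thus, by Lemma \ref{lm:V},
\[
\gamma\|u^k\|_+^2=(u-u^k,Vu^k)\le C\|u-u^k\|_+\|u\|_++Ckb_k,
\]
where $b_k=\sum_{l=k-1}^{k+2}\|u_l\|_+^2$ and $C$ does not depend on $k$. Since $\sum_kb_k<\infty$, we have $\liminf kb_k=0$. Hence $u=0$.
\end{proof}

For admissible $F$,
\[
(F^\circ,-LF)=(F,-LF)=\gamma\|F^\circ\|_+^2.
\]
By Theorem \ref{th:dense}, the rule $\cR(-LF)=F^\circ$ defines a bounded operator $\cR:\cH_-\to\cH_+$, with
\begin{equation}\label{R}
\|\cR\|\le1/\gamma,\qquad(\cR\phi,\phi)=\gamma\|\cR\phi\|_+^2,\qquad\cR^*=\cC\cR\cC.
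\end{equation}
The last equality follows from $(F',LF)=(\cC L\cC F',F)$ for admissible $F$ and $F'$. The operator $\cR$ commutes with reflections and permutations of the coordinates, under which $j=(j_e)$ transforms as a vector in $\cH$. Hence the matrix $(\cR j_e,j_{e'})$ is scalar.

\begin{definition}
The element $\cR j_e$ is the \emph{corrector}. The \emph{diffusion coefficient} is defined by
\begin{equation}\label{defD}
(\cR j_e,j_{e'})=\rho^2D(\rho)\,\delta_{ee'}.
\end{equation}
\end{definition}

The next lemma connects this definition with the gradient in \eqref{adm}.

\begin{lemma}\label{lm:slope}
If \eqref{adm} holds, then $\rho^2\partial_\rho\E_\rho g_e=(g_e,n_0)=-(F,j_e)$.
\end{lemma}
\begin{proof}
The first equality follows by differentiating the Gaussian density. For the second, take the covariance of \eqref{adm} with $n_x$, multiply by $x\cdot e$, and sum over $x$; the sum is finite. The right side gives $(g_e,n_0)$. The left side gives $-\sum_x(x\cdot e)\Cov_\rho(F,Kn_x)$, which is $-(F,j_e)$ by \eqref{cons}.
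\end{proof}

\begin{theorem}\label{th:D}
Put $\sigma^2(\rho)=(2\rho)^{-2}\E_\rho\big[(v(n_e)-v(n_0))^2n_0n_e\big]$.
\begin{enumerate}
\item For every $\rho>0$,
\[
\frac{\gamma}{\gamma^2+\sigma^2(\rho)}\le D(\rho)\le\frac1\gamma.
\]
In particular, $D(\rho)\to1/\gamma$ as $\rho\to0$.
\item If $v$ is not constant, then $D(\rho)<1/\gamma$ for every $\rho>0$, and so $D$ is not constant.
\item Under \textbf{A2}, the function $D$ is smooth on $(0,\infty)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) We have $\|j_e\|^2=2\rho^2$, $\|j_e\|_-=\rho$, and $\|\cR j_e\|_+^2=\rho^2D/\gamma$. The upper bound is the Cauchy--Schwarz inequality in \eqref{defD}. By \eqref{Lz}, $Kj_e=0$ in $\cH$, so $\cR^*(2\gamma j_e+Vj_e)=j_e$. Therefore
\[
2\rho^2=(2\gamma j_e+Vj_e,\cR j_e)
\le2\rho\sqrt{\gamma^2+\sigma^2}\cdot\rho\sqrt{D/\gamma}.
\]
This is the lower bound. Scaling and dominated convergence give $\sigma(\rho)\to0$ as $\rho\to0$.

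(2) Equality in the upper bound forces $\cR j_e=j_e/(2\gamma)$. Then every admissible $F$ satisfies
\[
(F,j_e)=(-L^*F,\cR j_e)=(F,j_e)-\frac1{2\gamma}(F,Vj_e).
\]
Take $F=P(n_0,n_e)\re z_{0e}$, with a polynomial $P$. Since $\cC F=F$, the radial function $\Pi KF$ is odd under $\cC$, and hence zero. So $F$ is admissible, and
\[
0=(F,Vj_e)=\E_\rho\big[P(n_0,n_e)(v(n_e)-v(n_0))n_0n_e\big].
\]
Polynomials are dense in $L_2$ of the exponential law, so $v$ is constant.

(3) The substitution $\psi\to\sqrt\rho\,\psi$ shows that $D(\rho)$ is the coefficient at density one for the nonlinearity $v(\rho\,\cdot)$. By \textbf{A2}, this nonlinearity is a smooth function of $\rho$ in the supremum norm. For two bounded nonlinearities,
\[
\cR-\cR'=\cR(V-V')\cR',
\]
as one checks on the dense set of elements $L'F$. Smoothness follows from this identity, \eqref{R}, and Lemma \ref{lm:V}.
\end{proof}

\begin{example}
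For the cubic equation with $\lambda\ne0$, we have $\sigma^2=\lambda^2\rho^2$, and so $\gamma/(\gamma^2+\lambda^2\rho^2)\le D(\rho)<1/\gamma$.
\end{example}

\section{Equilibrium Fluctuations}\label{sec:fl}

In this section $\psi(0)$ has law $\mu_\rho$. For a local function $\phi$ and a continuous function $G$ on $\T$, put
\[
Y_t(G,\phi)=N^{-d/2}\sum_xG(x/N)\big(\tau_x\phi(\psi(N^2t))-\E_\rho\phi\big),
\]
and write $Y_t(G)=Y_t(G,n_0)$. Note that $\E Y_t(G,\phi)^2\to\|\phi\|^2\int G^2$.

\begin{theorem}\label{th:fluct}
Assume \textbf{A1}, and let $D=D(\rho)$.
\begin{enumerate}
\item The Green--Kubo formula holds:
\[
\lim_{N,t\to\infty}\frac1{2tN^d}\,
\E\Big(\int_0^t\sum_x\tau_xj_e(\psi(s))\,ds\Big)^2=\rho^2D.
\]
\item As $N\to\infty$, the family $Y_t(G)$ converges in finite-dimensional distributions to a centered Gaussian family. The covariances converge as well, and
\[
\E\,Y_t(G)Y_s(G')\to\rho^2\int_\T G\,e^{D|t-s|\Delta}G'\,dq.
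\]
\end{enumerate}
\end{theorem}
\begin{proof}
We first recall the forward-backward martingale bound \cite{KLO}. Let $\Phi$ be an oscillating function on the discrete torus, and put $\Psi=(-\gamma S)^{-1}\Phi$. Add the It\^o formulas for $\Psi$ along the process and along its time reversal. Since $L+L^*=2\gamma S$, this writes $2\int_0^t\Phi\,ds$ as a sum of two martingale increments, each of variance $2t\E_\rho[\Phi\Psi]$. Hence
\begin{equation}\label{KV}
\E\Big(\int_0^t\Phi(\psi(s))\,ds\Big)^2\le\frac{2t}\gamma\,\E_\rho\big[\Phi(-S)^{-1}\Phi\big].
\end{equation}

Fix $\varepsilon>0$. By Theorem \ref{th:dense}, there are admissible polynomials $F^e$ such that
\begin{equation}\label{FD}
j_e=-LF^e+\sum_{e'}\nabla_{e'}g^e_{e'}+r^e,\qquad\Pi r^e=0,\quad\|r^e\|_-\le\varepsilon.
\end{equation}
Then $\|(F^e)^\circ-\cR j_e\|_+\le\varepsilon/\gamma$. By \eqref{R}, \eqref{defD}, and Lemma \ref{lm:slope},
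\begin{equation}\label{FD2}
\gamma(F^e,-SF^{e'})=\rho^2D\delta_{ee'}+O(\varepsilon),\qquad
(g^e_{e'},n_0)=-\rho^2D\delta_{ee'}+O(\varepsilon).
\end{equation}

(1) Sum the shifts of \eqref{FD} over the torus and integrate in time. The gradients cancel. The first term gives a boundary term of variance $O(N^d)$ and a martingale of variance $2\gamma tN^d(F^e,-SF^e)$. By \eqref{KV}, the last term has variance at most $2tN^d\varepsilon^2/\gamma$. Let $N,t\to\infty$ and then $\varepsilon\to0$.

(2) Let $G$ be smooth. All errors below are measured in $L_2$, uniformly for $t\le T$. For oscillating $\phi$, \eqref{KV} gives
\begin{equation}\label{KV2}
\limsup_N\,\sup_{t\le T}\E\Big(N\int_0^tY_s(G,\phi)\,ds\Big)^2\le C\|\phi\|_-^2.
\end{equation}
For a polynomial $F$, the It\^o formula gives
\begin{equation}\label{mart}
-N\int_0^tY_s(G,LF)\,ds=M_t(G,F)+O(1/N),
\end{equation}
where $M(G,F)$ is a continuous martingale. By the law of large numbers under $\mu_\rho$, the bracket of $M(G,F)$ and $M(G',F')$ converges in $L_1$ to $2\gamma t(F,-SF')\int GG'$.

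We claim that every radial polynomial $g$ satisfies
\begin{equation}\label{BG}
\int_0^tY_s(G,g)\,ds=\rho^{-2}(g,n_0)\int_0^tY_s(G)\,ds+o(1).
\end{equation}
Indeed, $\Pi(\cH_1\oplus\cH_2)$ is spanned by $n_0$. By Lemma \ref{lm:cycles}(2), the function $g-\rho^{-2}(g,n_0)n_0$ is therefore a limit in $\cH$ of functions $\Pi KF=LF-(LF)^\circ$. The time integral for each of these is $O(1/N)$, by \eqref{KV2} and \eqref{mart}.

Put $\partial_e^NG(q)=N(G(q+e/N)-G(q))$. By \eqref{cons},
\[
Y_t(G)-Y_0(G)=N\sum_e\int_0^tY_s(\partial_e^NG,j_e)\,ds.
\]
Insert \eqref{FD}, sum by parts in the gradient terms, and use \eqref{FD2}--\eqref{BG}. We obtain
\[
Y_t(G)=Y_0(G)+D\int_0^tY_s(\Delta G)\,ds+M_t(G)+O(\varepsilon)+o(1),
\]
where $M(G)=\sum_eM(\partial_e^NG,F^e)$. The brackets of these martingales converge to deterministic limits of the form $2D\rho^2t\int\nabla G\cdot\nabla G'+O(\varepsilon)$. By the martingale central limit theorem, the martingales converge jointly to Brownian motions. These are independent of the limit of $Y_0$, which is white noise of variance $\rho^2$. If $\Delta G=-\kappa G$, then
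\[
Y_t(G)=e^{-D\kappa t}Y_0(G)+\int_0^te^{-D\kappa(t-s)}dM_s(G)+O(\varepsilon)+o(1).
\]
Letting $N\to\infty$ and then $\varepsilon\to0$ proves convergence in distribution for trigonometric polynomials. The bound $\E Y_t(G)^4\le C\sup G^4$ extends it to continuous $G$ and gives convergence of the covariances.
\end{proof}

\section{Local Equilibrium}\label{sec:le}

For the rest of the paper we assume \textbf{A2}. Let $\rho_0$ be a smooth positive function on $\T$. By Theorem \ref{th:D}, $D$ is smooth and positive. The classical theory of uniformly parabolic quasilinear equations \cite[Chapter V]{LSU} then gives a unique global smooth solution $\bar\rho(t,q)$ of \eqref{heat} with $\bar\rho(0,\cdot)=\rho_0$, and $\min\rho_0\le\bar\rho\le\max\rho_0$. Put $\beta=1/\bar\rho$.

Let $\nu_t^N$ be the law of independent circular Gaussian variables with variances $\bar\rho(t,x/N)$. Let $\mu_t^N$ be the law of $\psi(N^2t)$, with expectation $\E^t$. Denote the relative entropy per site by
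\[
\cE_N(t)=N^{-d}H(\mu_t^N\,|\,\nu_t^N).
\]
The assumption on the initial law is:
\begin{enumerate}
\item[\textbf{A3}] $\cE_N(0)\to0$ as $N\to\infty$.
\end{enumerate}
Until the last step of Section \ref{sec:hydro}, we also suppose that $\mu_0^N$ has a smooth positive density. Then so does $\mu^N_t$; call its Lebesgue density $f_t$.

Fix $T>0$. Let $P_N$ be the measure on $[0,T]\times\T\times\mathbb C^{\Z^d}$ whose integral $\av{\cdot}$ is given by
\[
\av{G\phi}=\int_0^TN^{-d}\sum_xG(t,x/N)\,\E^t[\tau_x\phi]\,dt;
\]
configurations are extended periodically. From now on $G$ denotes a smooth function on $[0,T]\times\T$. Let $\xi_N$ be the function on this space that corresponds to $N\Theta_x\log f_t$ at $q=x/N$, and put $\cI_N=\av{\xi_N^2}$.

All vector fields in $L$ are divergence free and tangent to spheres. The integrations by parts below are therefore made on a ball, whose radius is then sent to infinity. Differentiating $\int f_t\log f_t$ in this way, we get
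\begin{equation}\label{ent}
\cE_N(T)+\gamma\cI_N=\cE_N(0)
+\Big[N^{-d}\sum_x\big(\beta\,\E^tn_x-\log\beta\big)(t,x/N)\Big]_{t=0}^{t=T}.
\end{equation}
By \textbf{A3}, the entropy inequality, and conservation of mass, $\E^t\sum_xn_x\le CN^d$. Hence $\cI_N\le C$ and $\sup_{t\le T}\cE_N(t)\le C$.

Say that a function has \emph{linear growth} if it is bounded in absolute value by $C(1+\sum_{x\in\Lambda}n_x)$ for some finite $\Lambda$. If $F$ and $LF$ have linear growth, the It\^o formula gives
\begin{equation}\label{stat}
|\av{G\,LF}|\le CN^{-2}\|G\|_{C^1}.
\end{equation}
For $G=1$ it is enough, by monotone convergence, that $F$ and the negative part of $LF$ have linear growth.

The operator $\Theta_x(-S)^{-1}$ is convolution in finitely many phases with an integrable kernel, so it preserves radial bounds up to a constant. If $\phi$ is oscillating and $\phi^2$ has linear growth, integration by parts gives
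\begin{equation}\label{fisher}
N\av{G\phi}=\av{\xi_N\,G\,\cD\phi}+O\big(\|G\|_{C^1}/N\big)=O\big(\|G\|_{C^1}\big).
\end{equation}

The bound on the entropy does not make the masses uniformly integrable. The following substitute says that a very large mass is seldom next to a bounded one.

\begin{definition}
A local function $\phi$ is \emph{tame} if $\phi^2\le C+\sum\epsilon(n_x)\,n_y$, where the sum is over finitely many pairs $x\sim y$, and $\epsilon$ is a bounded function that tends to zero at infinity.
\end{definition}
By \textbf{A2} and \eqref{Lz}, the function $Vj_e$ is tame. If $\phi$ is tame, then so are $\phi^\circ$ and $\cD\phi^\circ$.

\begin{lemma}\label{lm:ui}
If $\phi$ is tame, then $\phi^2$ is uniformly integrable under the measures $P_N$.
\end{lemma}
\begin{proof}
Put $\Xi=\sum_{y\sim0}\psi_y$ and $m=1+\sum_{y\sim0}n_y$. Since $\av m\le C$, it is enough to show that $m\,1_{\{n_0\le M\}}$ is uniformly integrable for every $M$. We use twice that the Hessian of $z\mapsto(c^2+|z|^2)^{1/2}$ on $\mathbb C=\mathbb R^2$ is at least $c^2(c^2+|z|^2)^{-3/2}I$.

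First take
\[
F=\big(i\Xi\sqrt{1+|\Xi|^2}\big)\cdot\frac{\psi_0}{\sqrt{1+n_0}},
\]
where the dot is the inner product of $\mathbb R^2$. The second factor is the gradient of $\sqrt{1+|\psi_0|^2}$, and $K\psi_0=i\Xi$. Hence the term of $LF$ in which $K$ acts on this factor is at least $|\Xi|^3(1+n_0)^{-3/2}$. The first factor has first derivatives $O(1+|\Xi|)$ and bounded second derivatives. Since $v$ is bounded, $F$ and all other terms of $LF$ have linear growth. By \eqref{stat},
\[
\av{|\Xi|^3\,1_{\{n_0\le M\}}}\le C_M.
\]

Next take $F=\sqrt m\,\sqrt{\delta^2m+|\Xi|^2}$, with $0<\delta\le1$. Both factors are Lipschitz functions of $\psi$, so $F$, $KF$, and $VF$ have linear growth uniformly in $\delta$. Since $m$ is radial, the Hessian bound gives
\[
SF\ge\frac{m-1}{3\delta}\,1_{\{|\Xi|^2\le\delta^2m\}}-Cm.
\]
By \eqref{stat}, $\av{(m-1)1_{\{|\Xi|^2\le\delta^2m\}}}\le C\delta$.

Where $m>R\ge2$ and $|\Xi|^2>\delta^2m$, we have $m\le\delta^{-3}R^{-1/2}|\Xi|^3$. Therefore
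\[
\av{m\,1_{\{m>R,\ n_0\le M\}}}\le C\delta+C_M\delta^{-3}R^{-1/2}.
\]
Let $R\to\infty$ and then $\delta\to0$.
\end{proof}

Let $\cT$ be the class of local functions $F$ such that all derivatives of $F$ grow at most polynomially, $F$ and $\Theta_x^2F$ are bounded, and $|\nabla_{\psi_x}F|\le C(1+n_x)^{-1/2}$ for all $x$. This class is an algebra, and it contains $C_0^\infty(\mathbb C^\Lambda)$ for finite $\Lambda$. If $F\in\cT$, then $LF$ is tame.

\begin{proposition}\label{pr:limit}
Every sequence $N\to\infty$ has a subsequence along which the following statements hold.
\begin{enumerate}
\item $P_N$ converges weakly to $P=\int Q(dt,dq,d\rho)\,\mu_\rho$. Here $Q$ is a measure on $[0,T]\times\T\times[0,\infty)$ with marginal $dt\,dq$, and $\int\rho\,dQ<\infty$.
\item For some finite non-negative measure $\mathfrak m$ on $[0,T]\times\T$,
\[
\av{Gn_0}\to\int G\rho\,dQ+\int G\,d\mathfrak m.
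\]
\item There is $\xi\in L_2(P)$ such that $\int\xi^2dP\le\liminf\cI_N$ and, for every tame oscillating $\phi$,
\begin{equation}\label{resp}
N\av{G\phi}\to\int G\,u(\phi)\,dQ,\qquad
u(\phi)=\E_\rho\big[\xi(t,q,\cdot)\,\cD\phi^\circ\big].
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
The bound $\av{n_x}\le C$ gives tightness. Let $P$ be a limit, and let $P_{t,q}$ be its conditional laws. We identify them in the manner of \cite{FFL}. By \eqref{fisher}, almost every $P_{t,q}$ is invariant under the rotation of each phase. By \eqref{stat} and Lemma \ref{lm:ui}, it then satisfies $\int KF\,dP_{t,q}=0$ for all $F\in C_0^\infty(\mathbb C^\Lambda)$ and all cubes $\Lambda$. If $I_x$ changes the sign of $\psi_x$, then for $x\sim y$
\[
4X_{xy}=K-I_xKI_x-I_yKI_y+I_xI_yKI_xI_y.
\]
Hence $P_{t,q}$ is also invariant under the flow of each $X_{xy}$. The flows of $X_{xy}$ and $\Theta_x$ within $\Lambda$ generate the unitary group of $\mathbb C^\Lambda$, so all the marginals are spherically symmetric. By the theorem of Schoenberg and Freedman \cite{Kal}, an infinite sequence with this property is a scale mixture of independent centered Gaussian sequences. This proves (1), and (2) follows from Fatou's lemma.

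By the Cauchy--Schwarz inequality, the signed measures $\xi_NP_N$ are bounded and tight, and every limit has the form $\xi P$ with $\int\xi^2dP\le\liminf\cI_N$. Lemma \ref{lm:ui} extends the convergence from bounded functions to tame ones. Now (3) follows from \eqref{fisher}.
\end{proof}

The formula for $u(\phi)$ in \eqref{resp} makes sense for every local $\phi$. By \eqref{Dphi}, for $Q$-almost all $(t,q,\rho)$ with $\rho>0$, it defines an element of $\cH_+$, and
\begin{equation}\label{unorm}
\|u\|_+^2\le\E_\rho\xi^2.
\end{equation}
At $\rho=0$ we have $u=0$.

\section{Fick's Law}\label{sec:fick}

In this section we determine $u$, which is the correction of order $1/N$ to local equilibrium. We do not yet know that $Q$ is carried by the graph of a function, so the gradient of the density must be defined as well.

\begin{theorem}\label{th:fick}
There is a measurable vector field $p(t,q,\rho)$, equal to zero at $\rho=0$, with the following properties.
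\begin{enumerate}
\item If $a\in C^1[0,\infty)$ is constant for large $\rho$, then
\begin{equation}\label{chain}
\int G\,a'(\rho)\,p_e\,dQ=-\int\partial_eG\,a(\rho)\,dQ.
\end{equation}
\item Almost everywhere on $\{\rho>0\}$,
\begin{equation}\label{fick}
u(j_e)=-Dp_e,\quad u(Vj_e)=2(1-\gamma D)p_e,\quad
\gamma\|u\|_+^2=\frac D{\rho^2}|p|^2.
\end{equation}
\end{enumerate}
\end{theorem}
\begin{proof}
Write $U(F)=u(LF)$ and $\tilde g(\rho)=\E_\rho g$. Fix $e$. Call $(F,g)$ a \emph{pair} if $F,g\in\cT$, $g$ is radial, and $\Pi KF=\nabla_eg$. For a pair, $LF=(LF)^\circ+\nabla_eg$. Hence \eqref{stat}, \eqref{resp}, and summation by parts give
\begin{equation}\label{pair}
\int G\,U(F)\,dQ=\int\partial_eG\,\tilde g\,dQ.
\end{equation}
We turn this into a pointwise identity by multiplying pairs by distant functions that measure the density.

\emph{Step 1: Explicit pairs.} For $b\ge0$ and $x\sim y$, put
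\[
\zeta_b(z)=z\int_0^1e^{-br|z|^2}dr,\qquad
J^b_{xy}=b\,\im\big(\overline{\zeta_b(\psi_x)}\,\zeta_b(\psi_y)\big).
\]
Then $J^b_{xy}\in\cT$. For $b>0$ it has the form $c\,j_{xy}$, where
\[
2c\,n_xn_y=b^{-1}(1-e^{-bn_x})(1-e^{-bn_y}).
\]
Lemma \ref{lm:div} gives $\Pi KJ^b_{xy}=e^{-bn_y}-e^{-bn_x}$.

More generally, order distinct sites $x_1,\dots,x_l$ so that $x_i\cdot e$ does not increase, and put
\begin{equation}\label{prod}
\begin{split}
g&=\prod_i\exp(-b_in_{x_i}),\\
F&=\sum_iJ^{b_i}_{x_i,x_i+e}\prod_{r<i}\exp(-b_rn_{x_r+e})\prod_{r>i}\exp(-b_rn_{x_r}).
\end{split}
\end{equation}
Because of the ordering, the products in the $i$th term involve neither $x_i$ nor $x_i+e$. By Lemma \ref{lm:div}, the sum for $\Pi KF$ telescopes to $\nabla_eg$. So $(F,g)$ is a pair.

\emph{Step 2: A product rule.} If $F,F'\in\cT$, then, as $|y|\to\infty$,
\begin{equation}\label{leib}
U(F\,\tau_yF')\to U(F)\,\E_\rho F'+U(F')\,\E_\rho F\qquad\text{in }L_1(Q).
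\end{equation}
Indeed, for large $y$ we have $L(F\tau_yF')=LF\,\tau_yF'+F\,\tau_yLF'$, and $LF$ and $LF'$ are centered. If $\phi$ and $\phi'$ are centered local functions, then $\phi\,\tau_y\phi'$ is bounded in $\cH$ and is eventually orthogonal to any given local function. So it tends weakly to zero, which proves \eqref{leib} pointwise. The left side is dominated by $C(\E_\rho\xi^2)^{1/2}(1+\rho)^{1/2}$, and this function is in $L_1(Q)$.

\emph{Step 3: Localization in the density.} Put $h=e^{-n_0}$, $J=J^1_{0e}$, and $s=\E_\rho h=1/(1+\rho)$. For radial $F\in\cT$ and $k\ge0$,
\[
\int G\big[s^kU(F)+ks^{k-1}U(h)\,\E_\rho F\big]dQ=0.
\]
For $k=0$ this is \eqref{pair}. To pass from $k$ to $k+1$, replace $F$ by $F\tau_yh$ and use \eqref{leib}. Take $F=1$. Since polynomials in $s$ are dense in $C[0,1]$, we get $U(h)=0$ almost everywhere.

If $(F,g)$ is a pair, then for large $y$ so is
\[
\big(F\,\tau_yh+\tau_eg\;\tau_yJ,\ \ g\,\tau_yh\big),
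\]
because $\Pi$ factorizes over disjoint sets of sites and $\Pi KJ=\nabla_eh$. Since $U(h)=0$ and $\E_\rho J=0$, the value of $U$ on the first component tends to $sU(F)+\tilde gU(J)$. Induction starting from \eqref{pair} now gives, for all pairs,
\[
\int G\big[A(s)U(F)+A'(s)\,\tilde g\,U(J)\big]dQ=\int\partial_eG\,A(s)\,\tilde g\,dQ
\]
when $A(s)=s^k$. By approximation, the same holds for $A\in C^1[0,1]$.

Define $p_e=(1+\rho)^2U(J)$, and put $a(\rho)=A(s)$. Then $A'(s)U(J)=-a'(\rho)p_e$, and the last identity becomes
\begin{equation}\label{loc}
\int G\big[a\,U(F)-a'\tilde g\,p_e\big]dQ=\int\partial_eG\,a\tilde g\,dQ.
\end{equation}
The pair $(0,1)$ gives \eqref{chain}. For $a\in C_0^\infty(0,\infty)$, apply \eqref{chain} to $a\tilde g$ and add the result to \eqref{loc}. Since $G$ and $a$ are arbitrary,
\begin{equation}\label{point}
U(F)=-p_e\,\partial_\rho\E_\rho g\qquad\text{almost everywhere on }\{\rho>0\}.
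\end{equation}

\emph{Step 4: Passage to polynomials.} Outside one null set, \eqref{point} holds for all the pairs \eqref{prod} with rational $b_i$. These pairs are smooth in $(b,\psi)$, with derivatives bounded by polynomials in $\psi$, uniformly for $b\in[0,1]^l$. We may therefore differentiate in $b$ at $b=0$. Thus, for every radial polynomial $g$ and every $e$, there is a polynomial $F$ with $\Pi KF=\nabla_eg$ that satisfies \eqref{point}.

Next let $F$ be a polynomial with $\Pi KF=0$, depending on the sites of a cube $\Lambda$. Put $\chi_R=\chi(R^{-1}\sum_{x\in\Lambda}n_x)$, where $\chi\in C_0^\infty(\mathbb R)$ equals one near zero. By \eqref{cons}, $K\chi_R$ is a radial multiple of a sum of currents $j_{xy}$ with $x\in\Lambda$ and $y\notin\Lambda$. Hence $\Pi(FK\chi_R)=0$, and $(\chi_RF,0)$ is a pair. Letting $R\to\infty$ in \eqref{point} gives $U(F)=0$.

Every admissible polynomial is a sum of polynomials of these two kinds, and the admissible polynomials have a countable basis. By Lemma \ref{lm:slope}, almost everywhere on $\{\rho>0\}$,
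\begin{equation}\label{cell}
u(LF)=\rho^{-2}(F,p\cdot j)\qquad\text{for all admissible }F.
\end{equation}
By Theorem \ref{th:dense}, this means $u=-\rho^{-2}\cR^*(p\cdot j)$. The first and third equalities in \eqref{fick} follow from \eqref{R}, \eqref{defD}, and $\cC j=-j$. For the second, take $F=j_e$ in \eqref{cell}, and recall that $Lj_e=Vj_e-2\gamma j_e$ in $\cH$.
\end{proof}

\section{The Nonlinear Heat Equation}\label{sec:hydro}

\begin{theorem}\label{th:hydro}
Let $d\ge1$ and $\gamma>0$, and assume \textbf{A2} and \textbf{A3}. Then, for every $t\ge0$,
\[
\lim_{N\to\infty}N^{-d}H(\mu_t^N\,|\,\nu_t^N)=0.
\]
Consequently, if $\phi$ is a bounded local function or $\phi=n_0$, and $G\in C(\T)$, then
\[
N^{-d}\sum_xG(x/N)\,\tau_x\phi(\psi(N^2t))\to\int_\T G(q)\,\E_{\bar\rho(t,q)}\phi\,dq
\]
in probability. In particular, the mass density converges to the solution $\bar\rho$ of \eqref{heat}.
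\end{theorem}
\begin{proof}
Put $\cE(t)=\limsup_N\cE_N(t)$. Fix $T$, and choose a subsequence along which $\cE_N(T)\to\cE(T)$ and Proposition \ref{pr:limit} holds. Write $|\mathfrak m|$ for the total mass of $\mathfrak m$.

\emph{Step 1: The current.} For $y\ne0$, \eqref{Lz} gives $2\gamma z_{0y}=(K+V-L)z_{0y}$. Here $Kz_{0y}$ is a sum of gradients of functions of linear growth. The function $Vz_{0y}$ is oscillating, and by \textbf{A2} its square has linear growth. Thus \eqref{stat} and \eqref{fisher} imply $\av{Gz_{0y}}\to0$.

Now apply $N\av{G\,\cdot\,}$ to \eqref{jdec}. Each term on the right is bounded by $C\|G\|_{C^1}$, and the last two tend to zero. By Proposition \ref{pr:limit} and \eqref{fick},
\[
N\av{Gj_e}\to\frac1\gamma\int\partial_eG\,\rho\,dQ+\frac1\gamma\int\partial_eG\,d\mathfrak m
+\int G\Big(\frac1\gamma-D\Big)p_e\,dQ.
\]
The function $(\gamma^{-1}-D)p_e=u(Vj_e)/(2\gamma)$ is integrable. Put $\Phi(\rho)=\int_0^\rho D(r)\,dr$. By truncation of $a'$ and dominated convergence, \eqref{chain} holds for $a=\rho/\gamma-\Phi$. Hence
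\begin{equation}\label{flux}
N\av{Gj_e}\to\int\partial_eG\,\Phi(\rho)\,dQ+\frac1\gamma\int\partial_eG\,d\mathfrak m.
\end{equation}

\emph{Step 2: The entropy balance.} By \eqref{cons}, the square bracket in \eqref{ent} equals
\[
\av{\partial_t\beta\,(n_0-\bar\rho)}+N\sum_e\av{\partial_e^N\beta\,j_e}.
\]
Pass to the limit using \eqref{flux}, and bound $\cI_N$ from below by \eqref{unorm} and \eqref{fick}. This gives
\[
\cE(T)\le C|\mathfrak m|+\int\Big[\partial_t\beta\,(\rho-\bar\rho)+\Delta\beta\,\Phi(\rho)
-\frac{D(\rho)}{\rho^2}|p|^2\Big]dQ,
\]
where the last term is read as zero at $\rho=0$.

Let $\chi\in C_0^\infty(0,\infty)$ equal one near $[\min\rho_0,\max\rho_0]$, and put $\Phi_\chi(\rho)=\int_0^\rho\chi(r)D(r)\,dr$. Completing the square,
\[
-\frac D{\rho^2}|p|^2\le2\chi D\,p\cdot\nabla\beta+\chi^2D\rho^2|\nabla\beta|^2.
\]
Apply \eqref{chain} with $a=\Phi_\chi$. We obtain $\cE(T)\le C|\mathfrak m|+\int W\,dQ$, where
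\[
W(t,q,\rho)=\partial_t\beta\,(\rho-\bar\rho)+\Delta\beta\,(\Phi-2\Phi_\chi)(\rho)
+\chi^2(\rho)D(\rho)\rho^2|\nabla\beta|^2.
\]

Since $\nabla\bar\rho=-\bar\rho^2\nabla\beta$, integration by parts gives $\int_\T W(t,q,\bar\rho)\,dq=0$. Moreover,
\[
\partial_\rho W(t,q,\bar\rho)=\partial_t\beta-D(\bar\rho)\Delta\beta
+(\rho^2D)'(\bar\rho)\,|\nabla\beta|^2=0,
\]
because this is equation \eqref{heat} written for $\beta$. The function $W$ is smooth for $\rho>0$, continuous up to $\rho=0$, and grows at most linearly. With $\Omega(z)=\sqrt{1+z^2}-1$, it follows that
\begin{equation}\label{pregron}
\cE(T)\le C\Big(|\mathfrak m|+\int\Omega(\rho-\bar\rho)\,dQ\Big).
\end{equation}
The constant is bounded for $T$ in bounded intervals.

\emph{Step 3: Closing the inequality.} Let $n^\ell$ be the average of $n_x$ over a cube with $\ell^d$ sites. The function $\Omega(n^\ell-\bar\rho)-n^\ell$ is bounded and continuous. By Proposition \ref{pr:limit} and Jensen's inequality,
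\begin{equation}\label{block}
\lim_N\av{\Omega(n^\ell-\bar\rho)}\ge|\mathfrak m|+\int\Omega(\rho-\bar\rho)\,dQ.
\end{equation}

Under $\nu_t^N$ the masses are independent exponential variables with bounded means. Let $Z_x$ be $\tau_xn^\ell$ minus its mean under this law; the mean is $\bar\rho(t,x/N)+O(\ell/N)$. Since $\Omega(z)\le\min(z^2,|z|)$, Bernstein's inequality gives
\[
\int\exp\big(c\,\ell^d\Omega(Z_x)\big)\,d\nu_t^N\le C,
\]
with $c>0$ and $C$ independent of $\ell$. Split the shifted cubes into at most $(2\ell)^d$ families of disjoint cubes. H\"older's inequality yields
\[
\log\int\exp\Big(2^{-d}c\sum_x\Omega(Z_x)\Big)d\nu_t^N\le CN^d\ell^{-d}.
\]
By the entropy inequality,
\[
\av{\Omega(n^\ell-\bar\rho)}\le C\int_0^T\cE_N(t)\,dt+C\ell^{-d}+C\ell/N.
\]
Combine this with \eqref{pregron} and \eqref{block}. Let $N\to\infty$, using the uniform bound on $\cE_N$, and then let $\ell\to\infty$. We obtain $\cE(T)\le C\int_0^T\cE(t)\,dt$. By Gronwall's inequality, $\cE=0$.

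\emph{Step 4: General initial laws.} For fixed $N$, apply the Ornstein--Uhlenbeck semigroup of $\nu_0^N$ to $\mu_0^N$ for a short time. This produces smooth positive densities that converge to $\mu_0^N$ in total variation and have no larger relative entropy. The corresponding laws at time $N^2t$ converge to $\mu_t^N$. Relative entropy is lower semicontinuous, so a diagonal choice of approximations removes the smoothness assumption.

Finally, under $\nu_t^N$ a fixed deviation of the empirical average in the statement has probability at most $e^{-cN^d}$ for large $N$. Since $\cE_N(t)\to0$, the entropy inequality shows that its probability under $\mu_t^N$ tends to zero.
\end{proof}

\begin{remark}\label{rm:cubic}
Assumption \textbf{A2} is used for the smoothness of $D$ and for the control of large masses. In particular, it makes the non-gradient term $Vj_e$ tame. For the cubic equation, $(Vj_e)^2$ has degree four in the masses, and the entropy does not control its mean. The coefficient $D$ and the fluctuation theorem are established above for that equation, but its hydrodynamic limit far from equilibrium is not proved here.
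\end{remark}

\end{document}
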